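# Nonrepetitive colouring of graphs of maximum degree Δ needs (1+o(1))Δ² colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\Delta\ge3$ we construct graphs of maximum degree $\Delta$ and arbitrarily large girth in which every nonrepetitive vertex colouring, and every nonrepetitive edge colouring, uses at least $(\Delta-1)^2$ colours. This matches the known upper bounds $\Delta^2+O(\Delta^{5/3})$, including the leading constant. For edge colourings it disproves the conjecture of Alon, Grytczuk, Hałuszczak and Riordan that $O(\Delta)$ colours suffice. For vertex colourings it closes the logarithmic gap left by the same authors in 2002. Random regular graphs satisfy almost the same bound. We also find the asymptotics for colourings avoiding $r$-th powers, and show that the rhythm threshold of graphs of maximum degree $\Delta$ is exactly $\Delta$.

## 1. Introduction

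A word is an *$r$-th power* if it equals $w^r$ for a nonempty word $w$. For $r\ge2$, let $\pi_r(G)$ be the least number of colours in a vertex colouring of $G$ such that no path has an $r$-th power as its sequence of vertex colours. Define $\pi'_r(G)$ in the same way for edge colourings. Graphs are finite and simple, and paths have no repeated vertices.

Colourings avoiding squares are called *nonrepetitive*. The parameters $\pi=\pi_2$ and $\pi'=\pi'_2$ are the *Thue chromatic number* and the *Thue chromatic index*. We write $\pi_r(\Delta)$ and $\pi_r'(\Delta)$ for the maxima over graphs of maximum degree at most $\Delta$.

Two questions have driven this subject since the paper of Alon, Grytczuk, Hałuszczak and Riordan [2]. One is whether planar graphs have bounded Thue chromatic number. Barát and Czap [4] proved the version for facial paths, and Dujmović, Esperet, Joret, Walczak and Wood [7] proved the full statement. The other is how $\pi$ and $\pi'$ grow with the maximum degree. We answer this second question asymptotically.

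### Previous results

* **Vertex colourings.** Alon et al. [2] proved $\Omega(\Delta^2/\log\Delta)\le\pi(\Delta)\le O(\Delta^2)$. Dujmović, Joret, Kozik and Wood [8] improved the upper bound to $\Delta^2+O(\Delta^{5/3})$; see Rosenfeld [12] for sharper lower-order terms. To our knowledge, the order of the lower bound has not been improved.
* **Edge colourings.** Alon et al. [2] proved $\pi'(\Delta)=O(\Delta^2)$, gave linear bounds for trees and complete graphs, and conjectured that $\pi'(\Delta)=O(\Delta)$. The best upper bound is $\Delta^2+O(\Delta^{5/3})$ [12], and only linear lower bounds were known. Wood's survey [13, §3.7] calls closing this gap an important open problem.
* **Higher powers.** For fixed $r$, Alon and Grytczuk [1] showed that $\pi_r(\Delta)$ is $\Delta^{r/(r-1)}$ up to a polylogarithmic factor. They defined the *rhythm threshold* $t(\Delta)=\min_r\pi_r(\Delta)$ and proved $(\Delta+1)/2\le t(\Delta)\le\Delta+1$.

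### New results

**Theorem 1.** *For all integers $\Delta\ge3$, $r\ge2$ and $g\ge3$, there is a graph $G$ of maximum degree $\Delta$ and girth at least $g$ such that*
$$\pi_r(G)\ge(\Delta-1)^{r/(r-1)}\qquad\text{and}\qquad\pi'_r(G)\ge(\Delta-1)^{r/(r-1)}.$$

**Corollary 2.**

1. *Both $\pi(\Delta)$ and $\pi'(\Delta)$ lie between $(\Delta-1)^2$ and $\Delta^2+O(\Delta^{5/3})$.*
2. *For each fixed $r\ge2$, both $\pi_r(\Delta)$ and $\pi'_r(\Delta)$ equal $(1+o(1))\Delta^{r/(r-1)}$ as $\Delta\to\infty$.*
3. *$t(\Delta)=\Delta$ for every $\Delta\ge3$.*

Almost all regular graphs are nearly extremal.

**Theorem 3.** *Fix $\Delta\ge4$ and $r\ge2$, and let $G$ be a uniformly random $\Delta$-regular graph on $n$ vertices. As $n\to\infty$ through even values, with probability tending to $1$ both $\pi_r(G)$ and $\pi'_r(G)$ are at least $(\Delta-2)^{r/(r-1)}$.*

### Idea of the proof

Take $r=2$ and $q<(\Delta-1)^2$ colours. We build a gadget with $m$ special vertices, called ports. The ports form a fixed fraction of its vertices, and any two are joined by a path of length little more than $\log_{\Delta-1}m$. In any $q$-colouring, these $m^2$ paths carry at most $m^\theta$ different words, for a constant $\theta<2$.

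Take many copies of the gadget, with $n$ ports in total, and add a random perfect matching on the ports. The gadgets have only exponentially many colourings in $n$. Fix one. Using hypergraph containers, we show that the matching completes a repetitive path except with probability $\exp(-Kn)$, where $K\to\infty$ as $m\to\infty$. A union bound finishes the proof. Every constant lost in the argument is absorbed by enlarging the gadget, which does not increase the degree. This is why the leading constant is sharp.

## 2. Tools

We use the container theorem of Balogh, Morris and Samotij [3, Theorem 2.2], applied to the family of all vertex sets of size at least $\delta v$. As in [3], hypergraphs may have multiple edges, and edges are counted with multiplicity. A vertex set is *independent* if it contains no edge.

**Container theorem.** *For every positive integer $L$, every $c>0$ and all $0<\varepsilon\le\delta<1$, there is $C\ge1$ with the following property. Let $H$ be an $L$-uniform hypergraph with $v$ vertices and $e(H)>0$ edges, and let $p\in(0,1)$. Suppose that*

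* *(C1) $e(H[A])\ge\varepsilon\, e(H)$ for every vertex set $A$ with $|A|\ge\delta v$;*
* *(C2) for $1\le j\le L$, every set of $j$ vertices lies in at most $c\,p^{j-1}e(H)/v$ edges.*

*Then each vertex set $T$ with $|T|\le Cpv$ can be assigned a vertex set $f(T)$ with $|f(T)|<\delta v$, so that every independent set $I$ satisfies $T\subseteq I\subseteq T\cup f(T)$ for some such $T$.*

Our use of this theorem is in the spirit of Nenadov and Steger's proof of the random Ramsey theorem [11].

We also use a standard convexity inequality, which goes back to Erdős [9].

**Box inequality.** *Let $E$ have measure $z$ in a product $X_0\times\dots\times X_{k-1}$ of finite probability spaces. Take $s$ samples from each factor, all independent. With probability at least $z^{s^k}$, all $s^k$ tuples consisting of one sample from each factor belong to $E$.*

*Proof.* Start with one sample from each factor, and pass to $s$ samples one factor at a time. Conditionally on the samples from the other factors, such a step raises the success probability to the power $s$. By Jensen's inequality, the new unconditional probability is at least the $s$-th power of the old one. ∎

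## 3. Adding a random matching

An *$(m,\sigma)$-kernel* on a finite set $U$ is a symmetric matrix $S$ indexed by $U$ such that its entries are rational numbers in $[0,1/m]$, its row sums equal $1$, and its eigenvalues are at least $-\sigma$.

For Theorem 1 we need only one example. If $U$ is partitioned into blocks of size $m$, put $S(a,b)=1/m$ when $a$ and $b$ lie in the same block, and $S(a,b)=0$ otherwise. This matrix is an orthogonal projection, so it is an $(m,\sigma)$-kernel for every $\sigma\ge0$.

**Theorem 4.** *Let $r,q,\Delta\ge2$ be integers, let $\Lambda\ge1$, and let $0<\theta<r/(r-1)$. There are $m_0\ge1$ and $\sigma>0$ with the following property. Suppose a real number $m\ge m_0$ and an integer $\ell\ge1$ satisfy*
$$q^{\ell+2}\le m^\theta,$$
*and $n$ is even and sufficiently large in terms of all these parameters.*

*Let $F$ be a graph of maximum degree at most $\Delta$, with at most $\Lambda n$ vertices and at most $\Lambda n$ edges. Let $U$ be a set of $n$ vertices of $F$. Suppose that $U$ has an $(m,\sigma)$-kernel $S$ with $S(a,b)=0$ whenever $\operatorname{dist}_F(a,b)>\ell$. Let $M$ be a uniformly random perfect matching of the complete graph on $U$. Then, with probability at least $1-2^{1-n}$,*
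$$\pi_r(F\cup M)>q\qquad\text{and}\qquad\pi'_r(F\cup M)>q.$$

The proof occupies the rest of this section.

### 3.1 Constants

Choose an even integer $k\ge4$ so large that, with
$$L=rk,\qquad\alpha=\frac{L+1-k}{L-1},$$
we have $\theta\alpha<1$. This is possible because $\alpha\to(r-1)/r$ as $k\to\infty$. Next choose $\delta\in(0,1)$, and then $\sigma>0$, so that
$$(24q\sqrt\delta)^{1/(4q)}\le\frac1{2q^\Lambda},\qquad(1+\sigma)^k-1\le\frac{\delta^k}{2^{k+1}}.\tag{1}$$
Put
$$\varepsilon=\frac13\left(\frac{\delta^k}{2^{k+1}}\right)^{(r+1)^k},\qquad c=\frac{(2L)^L}{\varepsilon},$$
and let $C$ be given by the container theorem for $L,c,\varepsilon,\delta$. None of these constants depends on $m$, $\ell$ or $n$.

Define
$$D=\frac{k\,m^\theta}{\varepsilon},\qquad p=\frac{D^\alpha}{mn},\qquad h=\left\lceil\frac n{4q}\right\rceil,\qquad v=\binom n2.$$
Since $pn=(k/\varepsilon)^\alpha m^{\theta\alpha-1}$, we can choose $m_0\ge1$ so that
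$$pn\le\frac1{4qC}\qquad\text{for all }m\ge m_0.\tag{2}$$
Note that $D\ge1$ and $0<p<1$. For large $n$ we also have $h\le n/(2q)\le n/4$.

### 3.2 Transits and chains

A *transit* is an ordered pair $(a,b)\in U^2$ with $S(a,b)>0$, where $a=b$ is allowed. Define a probability measure on transits by $\nu(a,b)=S(a,b)/n$. Both marginals of $\nu$ are uniform on $U$, and $\nu(a,b)\le1/(mn)$.

For each transit $x=(a,b)$, fix a shortest path $P(x)$ from $a$ to $b$ in $F$. It has at most $\ell$ edges.

A *labelling* is a function $\varphi$ on the transits that takes at most $m^\theta$ values. A *$\varphi$-chain* is a sequence of transits $x_i=(a_i,b_i)$, $0\le i\le L$, such that

* $\varphi(x_i)=\varphi(x_j)$ whenever $i\equiv j\pmod k$;
* $\operatorname{dist}_F(a_i,a_j)>2\ell$ whenever $i\ne j$.

The second condition makes the paths $P(x_0),\dots,P(x_L)$ pairwise vertex-disjoint. The *links* of the chain are the pairs $\{b_{i-1},a_i\}$ for $1\le i\le L$. They are $L$ distinct members of $\binom U2$. A subset of $\binom U2$ is *$\varphi$-free* if it does not contain all the links of any $\varphi$-chain.

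**Proposition 5.** *For every labelling $\varphi$, the number of $\varphi$-free sets of size $h$ is at most $(12q\sqrt\delta\,n)^h$.*

We prove this in §§3.3–3.6, with $\varphi$ fixed throughout.

### 3.3 A random chain

Choose labels $w_0,\dots,w_{k-1}$ independently, each distributed as the label of a $\nu$-random transit. Given these labels, choose transits $x_0,\dots,x_L$ independently, drawing $x_i=(a_i,b_i)$ from $\nu$ conditioned on $\varphi(x_i)=w_{i\bmod k}$.

Call a label $w$ *popular* if $\nu(\varphi^{-1}(w))\ge1/D$. Let $\mathcal P$ be the event that $w_0,\dots,w_{k-1}$ are all popular. The unpopular labels have total measure at most $m^\theta/D=\varepsilon/k$, so $\Pr(\mathcal P)\ge1-\varepsilon$.

For $J\subseteq\{0,\dots,L\}$, let $\rho(J)$ be the number of residue classes modulo $k$ that meet $J$. For any transits $y_i$ ($i\in J$),
$$\Pr\big(\mathcal P\text{ and }x_i=y_i\text{ for all }i\in J\big)\le D^{|J|-\rho(J)}\prod_{i\in J}\nu(y_i).\tag{3}$$
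Indeed, the left side is zero unless, within each residue class, the $y_i$ share a popular label. Suppose a residue class contains $s\ge1$ indices of $J$, with common popular label $w$. The probability that $x_i=y_i$ for these $s$ indices is
$$\nu(\varphi^{-1}(w))^{1-s}\prod\nu(y_i)\le D^{s-1}\prod\nu(y_i),$$
where the products run over these indices. Different residue classes are independent, so (3) follows.

Call $(x_0,\dots,x_L)$ *good* if $\mathcal P$ holds and the sequence is a $\varphi$-chain. A ball of radius $2\ell$ in $F$ has at most $\Delta^{2\ell+1}$ vertices. So for $i\ne j$, (3) gives
$$\Pr\big(\mathcal P\text{ and }\operatorname{dist}_F(a_i,a_j)\le2\ell\big)\le D\Delta^{2\ell+1}/n.$$
Hence, for large $n$,
$$\Pr(\text{good})\ge1-\varepsilon-(L+1)^2D\Delta^{2\ell+1}/n\ge1-2\varepsilon.\tag{4}$$

### 3.4 Dense sets contain many chains

The essential feature of the next lemma is that its bound does not depend on the number of labels.

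**Lemma 6.** *Let $A\subseteq\binom U2$ with $|A|\ge\delta v$. With probability at least $\varepsilon$, the random sequence is good and all its links belong to $A$.*

*Proof.* Call a $k$-tuple of transits $(a'_0,b'_0),\dots,(a'_{k-1},b'_{k-1})$ *closed* if $\{b'_j,a'_{j+1}\}\in A$ for all $j$, with indices taken modulo $k$. Let $W$ be the adjacency matrix of the graph $(U,A)$ divided by $n$. The probability that $k$ independent $\nu$-random transits form a closed tuple is
$$\sum\prod_{j=0}^{k-1}S(a'_j,b'_j)\,W(b'_j,a'_{j+1})=\operatorname{tr}\big((SW)^k\big).$$

We first bound this trace from below. Let $u$ be the vector with all entries $1/\sqrt n$. Then $\langle u,Wu\rangle=2|A|/n^2\ge\delta/2$. The matrix $Q=S+\sigma I$ is positive semidefinite, and $Qu=(1+\sigma)u$. So the symmetric matrix $Y=Q^{1/2}WQ^{1/2}$ satisfies $\langle u,Yu\rangle\ge\delta/2$, and hence has an eigenvalue at least $\delta/2$. Since $k$ is even,
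$$\operatorname{tr}\big((QW)^k\big)=\operatorname{tr}(Y^k)\ge(\delta/2)^k.$$

The operator norm of $S$ is at most $1$, so both $W$ and $SW$ have Frobenius norm at most $1$. The trace of a product of two or more such matrices has absolute value at most $1$. Expanding $(QW)^k=(SW+\sigma W)^k$ and using (1), we obtain
$$\operatorname{tr}\big((SW)^k\big)\ge(\delta/2)^k-\big((1+\sigma)^k-1\big)\ge\frac{\delta^k}{2^{k+1}}.\tag{5}$$

Now condition on $w_0,\dots,w_{k-1}$. Let $X_j$ be the set $\varphi^{-1}(w_j)$ with the conditional measure, and let $z$ be the measure of the set of closed tuples in $X_0\times\dots\times X_{k-1}$. Averaging this product measure over the labels gives $\nu^{\otimes k}$. Thus $\mathbb Ez\ge\delta^k/2^{k+1}$ by (5).

The sequence $x_0,\dots,x_L$ uses at most $r+1$ independent samples from each $X_j$. Add further independent samples so that there are exactly $r+1$ from each. By the box inequality, with conditional probability at least $z^{(r+1)^k}$, every tuple consisting of one sample from each $X_j$ is closed. In that event $\{b_{i-1},a_i\}\in A$ for all $1\le i\le L$, because $x_{i-1}$ and $x_i$ occupy cyclically consecutive positions in one such tuple. By Jensen's inequality,
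$$\Pr\big(\{b_{i-1},a_i\}\in A\text{ for all }i\big)\ge\mathbb E\,z^{(r+1)^k}\ge(\mathbb Ez)^{(r+1)^k}\ge3\varepsilon.$$
Together with (4), this proves the lemma. ∎

### 3.5 The links are well spread

**Lemma 7.** *Let $T\subseteq\binom U2$ have size $j$, where $1\le j\le L$. The probability that the random sequence is good and every member of $T$ is one of its links is at most $(2L)^Lp^{j-1}/n^2$.*

*Proof.* There are at most $(2L)^j$ ways to assign distinct indices $i\in\{1,\dots,L\}$ to the members of $T$ and to decide, for each member, which end is $b_{i-1}$ and which is $a_i$. Fix one assignment. It suffices to show that the probability that $\mathcal P$ holds and this assignment is realised is at most $p^{j-1}/n^2$.

Let $I$ be the set of assigned indices, and suppose that it consists of $s$ maximal intervals. The assignment constrains the transits indexed by $J=I\cup(I-1)$, and $|J|=j+s$. Exactly $j-s$ of these transits have both coordinates prescribed. The other $2s$ have one coordinate prescribed. Summing (3) over the unprescribed coordinates bounds the probability by
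$$D^{|J|-\rho(J)}\,(mn)^{-(j-s)}\,n^{-2s}.\tag{6}$$

Suppose $s=1$. Then $J$ is an interval of $j+1$ integers, so
$$|J|-\rho(J)=\max\{0,\,j+1-k\}\le\alpha(j-1).$$
The inequality is clear for $j=1$. For $j\ge2$ it follows from
$$\frac{j+1-k}{j-1}=1-\frac{k-2}{j-1}\le1-\frac{k-2}{L-1}=\alpha.$$
Thus (6) is at most $\big(D^\alpha/(mn)\big)^{j-1}n^{-2}=p^{j-1}/n^2$.

Suppose $s\ge2$. Then (6) is at most $D^Ln^{-j-2}$, whereas $p^{j-1}/n^2\ge m^{-L}n^{-j-1}$. The required bound holds once $n\ge(Dm)^L$. ∎

### 3.6 Proof of Proposition 5

All probabilities in §3.3 are rational. Let $N_0$ be a common denominator of them. Define an $L$-uniform hypergraph $H$ on the vertex set $\binom U2$ as follows. For each good sequence $\mathbf x$, include its set of links as an edge with multiplicity $N_0\Pr(\mathbf x)$. Every $\varphi$-free set is independent in $H$.

Clearly $e(H)\le N_0$, so Lemma 6 gives (C1). Taking $A=\binom U2$ in that lemma gives $e(H)\ge\varepsilon N_0$. By Lemma 7, every set of $j$ vertices of $H$ lies in at most
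$$N_0(2L)^Lp^{j-1}/n^2\le c\,p^{j-1}e(H)/v$$
edges. This is (C2), so the container theorem applies.

By (2), $Cpv\le n/(8q)\le h/2$. An independent set of size $h$ therefore consists of a set $T$ of some size $i\le h/2$ together with $h-i$ elements of $f(T)$. The number of independent sets of size $h$ is thus at most
$$\sum_{0\le i\le h/2}\frac{v^i}{i!}\cdot\frac{(\delta v)^{h-i}}{(h-i)!}\le\frac{(2\sqrt\delta\,v)^h}{h!}\le\left(\frac{6\sqrt\delta\,v}{h}\right)^h\le(12q\sqrt\delta\,n)^h.$$
Here we used $h!\ge(h/3)^h$, $v\le n^2/2$ and $h\ge n/(4q)$. ∎

### 3.7 Proof of Theorem 4

Every vertex colouring or edge colouring of $F$ with colours $1,\dots,q$ defines a function $\varphi$ on transits: let $\varphi(x)$ be the word of colours read along $P(x)$. These words have length at most $\ell+1$, so there are at most $q^{\ell+2}\le m^\theta$ of them. Hence $\varphi$ is a labelling. Let $\Phi$ be the set of labellings obtained in this way. It does not depend on $M$, and $|\Phi|\le2q^{\Lambda n}$.

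Since $h\le n/4$, a given set of $h$ pairs is contained in $M$ with probability at most
$$\frac1{(n-1)(n-3)\cdots(n-2h+1)}\le(2/n)^h.$$
By Proposition 5 and (1), the probability that $M$ contains a $\varphi$-free set of size $h$ for some $\varphi\in\Phi$ is at most
$$2q^{\Lambda n}(24q\sqrt\delta)^h\le2q^{\Lambda n}(2q^\Lambda)^{-n}=2^{1-n}.$$
Fix a matching $M$ for which this does not happen.

**Edge colourings.** Consider any $q$-colouring of the edges of $F\cup M$, and let $\varphi\in\Phi$ come from its restriction to $F$. Some colour $\gamma$ appears on at least $n/(2q)\ge h$ edges of $M$. These edges therefore include all the links of a $\varphi$-chain $x_0,\dots,x_L$.

The paths $P(x_0),\dots,P(x_L)$ are vertex-disjoint, and the links join them into a single path of $F\cup M$. Write $w_i=\varphi(x_i)$. The edge colours on the subpath from $a_0$ to $a_L$ form the word
$$(w_0\,\gamma\,w_1\,\gamma\cdots w_{k-1}\,\gamma)^r.$$
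Hence $\pi'_r(F\cup M)>q$.

**Vertex colourings.** Consider any $q$-colouring of the vertices, with associated labelling $\varphi\in\Phi$. The matching $M$ contains all the links of a $\varphi$-chain, and these again join the paths $P(x_i)$ into a single path. With $w_i=\varphi(x_i)$, the vertex colours on the subpath from $a_0$ to $b_{L-1}$ form the word $(w_0w_1\cdots w_{k-1})^r$. Hence $\pi_r(F\cup M)>q$. ∎

## 4. Proof of Theorem 1

We use two classical facts about a uniformly random $\Delta$-regular graph on $N$ vertices, for fixed $\Delta\ge3$ and even $N\to\infty$.

* With probability tending to $1$, its diameter is $(1+o(1))\log_{\Delta-1}N$ (Bollobás and Fernandez de la Vega [6]).
* For fixed $g$, the probability that its girth is at least $g$ tends to a positive constant (Bollobás [5]).

So for every large even $N$ there is a $\Delta$-regular graph $B$ on $N$ vertices with both properties.

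**Parameters.** Let $q=\lceil(\Delta-1)^{r/(r-1)}\rceil-1$. Then $q\ge2$, and $\kappa=\log q/\log(\Delta-1)$ is less than $r/(r-1)$. Choose an integer $R\ge g$ and a real number $\theta$ with
$$(1+1/R)\kappa<\theta<\frac r{r-1}.$$
Put $\Lambda=\Delta^{R+3}$, and take $m_0$ and $\sigma$ from Theorem 4. These choices do not depend on $N$.

**The gadget.** Choose a maximal set of vertices of $B$ at pairwise distance at least $R+2$, and let $m$ be its size. The balls of radius $R+1$ around these vertices cover $B$, so $m\ge N/\Delta^{R+2}$. Mark one edge at each chosen vertex. Ends of distinct marked edges are at distance at least $R$.

Subdivide each marked edge once. Call the resulting graph $B'$, and call the $m$ new vertices *ports*. Distinct ports are at distance at least $R$ in $B'$. The numbers of vertices and of edges of $B'$ are both at most $\Delta N\le\Lambda m$.

A path of length $s$ in $B$ contains at most $s/R+1$ marked edges. Hence any two ports are at distance at most
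$$\ell=\big\lceil(1+1/R)\operatorname{diam}(B)\big\rceil+3$$
in $B'$. As $N\to\infty$, we have $q^{\ell+2}\le N^{(1+1/R)\kappa+o(1)}$ and $m=N^{1-o(1)}$. Fix $N$ so large that $m\ge m_0$ and $q^{\ell+2}\le m^\theta$.

**The graph.** Let $F$ be the disjoint union of a large even number of copies of $B'$. Let $U$ be the set of all ports, and let $n=|U|$. Put $S(a,b)=1/m$ if $a$ and $b$ are ports of the same copy, and $S(a,b)=0$ otherwise. All hypotheses of Theorem 4 hold. Hence there is a perfect matching $M$ on $U$ such that $G=F\cup M$ satisfies
$$\min\{\pi_r(G),\pi'_r(G)\}\ge q+1\ge(\Delta-1)^{r/(r-1)}.$$

In $G$, the ports have degree $3\le\Delta$ and all other vertices have degree $\Delta$. A cycle that avoids $M$ lies in a copy of $B'$, so it has length at least $g$. A cycle that uses an edge of $M$ contains a path of $F$ between two distinct ports, so it has length at least $R\ge g$. ∎

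## 5. Proof of Theorem 3

Put $d=\Delta-1\ge3$ and $q=\lceil(d-1)^{r/(r-1)}\rceil-1\ge2$. Choose $\theta$ with
$$\frac{\log q}{\log(d-1)}<\theta<\frac r{r-1},$$
and take $m_0$ and $\sigma$ from Theorem 4 with $\Lambda=d$. Fix an even integer $\ell$ so large that $m=(d-1)^\ell/(2\ell+1)$ satisfies
$$m\ge m_0,\qquad q^{\ell+2}\le m^\theta,\qquad(\ell+1)(d-1)^{-\ell/2}\le\sigma.$$

Let $F$ be a uniformly random $d$-regular graph on $n$ vertices, and let $U=V(F)$. With probability tending to $1$, $F$ contains no copy of any fixed graph with more edges than vertices [14, §2]. We may therefore assume that every ball of radius $\ell$ in $F$ induces a tree plus at most one extra edge. We now construct a kernel on $U$.

Let $A$ be the adjacency matrix of $F$. Let $A_j(a,b)$ be the number of non-backtracking walks of length $j$ from $a$ to $b$. Then $A_0=I$, $A_1=A$, $A_2=A^2-dI$, and $A_{j+1}=AA_j-(d-1)A_{j-1}$ for $j\ge2$. Consequently the matrices $X_j=A_j+A_{j-2}+A_{j-4}+\cdots$ satisfy
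$$X_0=I,\qquad X_1=A,\qquad X_{j+1}=AX_j-(d-1)X_{j-1}\quad(j\ge1).$$
This gives the well-known identity (see [10])
$$X_\ell=(d-1)^{\ell/2}\,\mathcal U_\ell\!\left(\frac A{2\sqrt{d-1}}\right),$$
where $\mathcal U_\ell$ is the Chebyshev polynomial of the second kind. We have $|\mathcal U_\ell|\le\ell+1$ on $[-1,1]$. Since $\ell$ is even, $\mathcal U_\ell$ is positive outside this interval. So every eigenvalue of $X_\ell$ is at least $-(\ell+1)(d-1)^{\ell/2}$.

Every entry of $X_\ell$ is at most $2\ell+1$. Indeed, a walk of length at most $\ell$ from $a$ stays in the ball of radius $\ell$ around $a$, which is a tree plus at most one extra edge. A non-backtracking walk there follows tree paths between its traversals of the extra edge, and it traverses that edge in only one direction. It is thus determined by its ends and its signed number of traversals, which lies in $[-\ell,\ell]$.

All rows of the symmetric matrix $X_\ell$ have the same sum $Z\ge(d-1)^\ell$. It follows that $S=X_\ell/Z$ is an $(m,\sigma)$-kernel, and it vanishes on pairs at distance greater than $\ell$. Let $M$ be an independent uniformly random perfect matching on $U$. By Theorem 4, with probability tending to $1$ both $\pi_r(F\cup M)$ and $\pi'_r(F\cup M)$ exceed $q$.

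The probability that $F$ and $M$ are edge-disjoint is bounded away from zero. Conditioned on this event, $F\cup M$ is contiguous to the uniformly random $\Delta$-regular graph [14, §4]. That is, a property holds with probability tending to $1$ in one model if and only if it does so in the other. The theorem follows. ∎

## 6. Upper bounds and proof of Corollary 2

The following upper bound is a direct application of Rosenfeld's counting method [12]. We include the proof because we need it for all $r$.

**Lemma 8.** *Let $\Delta\ge3$, $d=\Delta-1$ and $r\ge2$. Let $\beta\ge1$ be such that $x=d^r/\beta^{r-1}<1$. If $q$ is an integer with*
$$q\ge\beta\left(1+\frac{rx}{d(1-x)^2}\right),$$
*then $\pi_r(\Delta)\le q$ and $\pi'_r(\Delta)\le q$.*

*Proof.* Let $G$ have maximum degree at most $\Delta$. By *elements* we mean its vertices or its edges, according to which are being coloured. For $s\ge2$, a given element lies on at most $sd^{s-1}$ paths with $s$ elements. For an edge, choose its position and extend the path in both directions. For a vertex, the number is at most $s\Delta d^{s-2}/2\le sd^{s-1}$.

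Call a $q$-colouring of a set $Y$ of elements *valid* if no path with all its elements in $Y$ is coloured as an $r$-th power. Let $N(Y)$ be the number of valid colourings, so that $N(\emptyset)=1$. We prove by induction on $|Y|$ that $N(Y)\ge\beta N(Y-y)$ for all $y\in Y$. This implies the lemma.

Exactly $qN(Y-y)-N(Y)$ colourings of $Y$ are valid on $Y-y$ but not on $Y$. Each of them has an $r$-th power on a path through $y$ with all its elements in $Y$.

Fix such a path, with $rj$ elements, and split it into $r$ blocks of length $j$. Keep one block that avoids $y$, and delete the other $r-1$ blocks from $Y$. The colouring is determined by its restriction to the remaining set, and this restriction is valid. The remaining set is obtained from $Y-y$ by deleting $(r-1)j-1$ elements. By induction it has at most $\beta^{1-(r-1)j}N(Y-y)$ valid colourings. Therefore
$$\frac{N(Y)}{N(Y-y)}\ge q-\sum_{j\ge1}rj\,d^{rj-1}\beta^{1-(r-1)j}=q-\frac{r\beta x}{d(1-x)^2}\ge\beta.\qquad∎$$

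**Proof of Corollary 2.** Fix $r$. In Lemma 8 take $x=1-d^{-1/3}$ and $\beta=(d^r/x)^{1/(r-1)}$. This bounds both $\pi_r(\Delta)$ and $\pi'_r(\Delta)$ by
$$\big(1+O_r(\Delta^{-1/3})\big)\Delta^{r/(r-1)}.$$
Together with Theorem 1, this proves parts 1 and 2.

For part 3, fix $\Delta\ge3$. Theorem 1 gives $\pi_r(\Delta)\ge(\Delta-1)^{r/(r-1)}>\Delta-1$ for every $r$, so $t(\Delta)\ge\Delta$. Now take $\beta=d+\tfrac12$ in Lemma 8. Then $x=\beta(d/\beta)^r$, so $rx\to0$ as $r\to\infty$. For large $r$ the lemma therefore applies with $q=d+1=\Delta$. Hence $t(\Delta)=\Delta$. The same argument shows that $\min_r\pi'_r(\Delta)=\Delta$. ∎

## 7. Concluding remarks

Rosenfeld [12] proved the upper bound $\Delta^2+O(\Delta^{5/3})$ also for the list versions of $\pi$ and $\pi'$, and for the total Thue number. Each of these parameters is at least $\pi$ or $\pi'$. So by Theorem 1, the maximum of each over graphs of maximum degree $\Delta$ is also $(1+o(1))\Delta^2$.

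The second-order term remains open. The differences $\pi(\Delta)-(\Delta-1)^2$ and $\pi'(\Delta)-(\Delta-1)^2$ lie between $0$ and $O(\Delta^{5/3})$.
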